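\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\one}{\mathbf1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We show that two rational, topologically ordered commuting projector models in the plane have equivalent categories of anyons if and only if their ground states differ by a finite-depth circuit and an invertible state. Sites may be infinite-dimensional, and neither a gapped boundary nor translation invariance is assumed. We also attach such a model to every conformal net of finite index, so that the classification includes chiral topological orders.
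\end{abstract}

\title{Classification of commuting projector topological orders by their anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A topological order in two dimensions is expected to be determined by its category of anyons, up to stacking with an invertible order such as the $E_8$ state \cite{Ki,KW}. This expectation lies behind the search for a local datum whose center is a given modular tensor category $\CC$. Kong and Zheng found such a datum, the self-enriched monoidal category $\CC^\sharp$ \cite{KZ1}, and used it to describe gapless edges \cite{KZ2}. Fully local field theories for all $\CC$ were constructed in \cite{FST}. These results start from the category, and they do not say that two physical systems with the same anyons are in the same phase. Under a duality hypothesis, the anyons of a gapped ground state are known to form a braided tensor category which depends only on the phase \cite{Na,Og}. In the converse direction, Kim and Ranard \cite{KR} showed that a state which satisfies the entanglement bootstrap axioms and has a gapped boundary is connected by a circuit to a Levin--Wen state. The gapped boundary is essential to their method, which therefore does not reach the orders for which enrichment was introduced.

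We prove the converse for commuting projector models, with no assumption on the boundary. Two rational models have equivalent categories of anyons if and only if their ground states differ by a circuit and an invertible state, and also if and only if they differ by a locality-preserving automorphism (see Theorem \ref{thm:main}). In particular, a model without anyons is invertible (see Corollary \ref{cor:inv}). Models with finite-dimensional sites are expected to realize only Drinfeld centers of fusion categories; see \cite{HJJY} for a proof under hypotheses on the boundary algebra. For this reason we allow infinite-dimensional sites, as was done for invertible states in \cite{JST}. Every conformal net of finite index then gives a model to which the theorem applies (see Proposition \ref{prop:chiral}).

There is no standard chiral state to compare with, so we compare the two models directly. We remove the terms of each Hamiltonian on a lattice of small holes. The local operators of the resulting code depend only on the category of anyons, and they form a lattice version of $\CC^\sharp$ (see Theorem \ref{thm:logical}). A circuit takes every state into this code (see Proposition \ref{prop:decoder}). It follows that the ground state of the first model can be swapped out of the code of the second, and what is left behind is invertible.

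The theorem concerns the phases that contain a commuting projector model. We do not prove that every gapped phase contains one, or that every modular tensor category occurs, and we do not classify the invertible states.

\section{Commuting projector models}

Each site $s\in\Z^2$ carries a separable infinite-dimensional Hilbert space $H_s$. For a finite set $X$ of sites, $\CA(X)$ is the algebra of bounded operators on $H_X=\bigotimes_{s\in X}H_s$. For infinite $X$ it is the union of these algebras over the finite subsets, and $\CA=\CA(\Z^2)$. States and representations are required to be normal on $\CA(X)$ for finite $X$, and all Hilbert spaces are separable. The functional defined by a vector $\xi$ is denoted by $\omega_\xi$.

Distances are taken in the maximum norm, and $X^{+k}$ is the $k$-neighborhood of $X$. A \emph{disc} is a finite set of sites whose unit squares form a topological closed disc. Lattices are stacked by taking tensor products site by site, and $0$ denotes a pure product state on any lattice.

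\begin{defn}
A \emph{circuit} is an automorphism of $\CA$ composed of finitely many layers, each of which is the conjugation by a family of unitaries (the \emph{gates}) with disjoint supports of bounded diameter. Two states are \emph{equivalent}, written $\chi\sim\chi'$, if $\chi\otimes0$ and $\chi'\otimes0$ differ by a circuit, after an identification of the Hilbert spaces at each site. A state $\iota$ is \emph{invertible} if $\iota\otimes\iota'\sim0$ for some state $\iota'$.

A \emph{quantum cellular automaton} (QCA) is a $*$-isomorphism $\alpha$ between the algebras of two lattices such that, for some $k$, both $\alpha$ and $\alpha^{-1}$ map the algebra of each finite set $X$ normally into that of $X^{+k}$.
\end{defn}

\begin{defn}\label{def:model}
A \emph{model} is a family of commuting projections $p_s\in\CA(\{s\}^{+1})$, called \emph{terms}, such that $P(X)=\prod_{s\in X}p_s$ is nonzero for finite $X$. It is \emph{topological} if the following conditions hold for every disc $D$.
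\begin{itemize}
\item[(T1)] For $x\in\CA(D)$, the operator $P(D^{+1})xP(D^{+1})$ is a multiple of $P(D^{+1})$.
\item[(T2)] For every finite set $X$ there is a finite set $Y\subset D^c$ such that
$$P(Y)\CA(X)P(Y)\subset P(Y)\CA(D^{+1})P(Y).$$
\end{itemize}
\end{defn}

\begin{rem}
Condition (T1) is the local topological order condition of \cite{BHM}, imposed on all discs. Condition (T2) says that if the terms in $D$ are removed, then the operators on the remaining ground space can be implemented near $D$. It is a variant of the stability condition of \cite{Ha} and of the boundary axioms of \cite{JNPW}. Longer ranges and wider margins are reduced to the above form by grouping sites into blocks. A finite-dimensional site is included by adding an infinite-dimensional ancilla in a fixed state.
\end{rem}

Fix a topological model. We say that the term $p_s$ \emph{lies in} $X$ if $s\in X$, that its support is $\{s\}^{+1}$, and that a vector or state \emph{satisfies} it if $p_s=1$ on that vector or state. The scalars in (T1) define a state $\omega$, the \emph{ground state}. It is the only state satisfying all terms, hence it is pure. Let $(H,\Omega)$ be its GNS representation, the \emph{vacuum}.

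Let $X$ be a disc, an increasing union of discs, or a union of two discs at distance at least $3$. By (T1), in any representation,
\begin{equation}\label{eq:T1}
\omega_\xi=\|\xi\|^2\omega\ \text{ on }\CA(X)\quad\text{if $\xi$ satisfies the terms in }X^{+1}.
\end{equation}
For infinite $X$ we define $P(X)$ in each representation as a strong limit. On $H$, the projections $P(B^c)$ increase to $1$ as the square $B$ grows. By (T2), for every disc $D$,
\begin{equation}\label{eq:T2}
P(D^c)\CA\Omega\subset\CA(D^{+3})\Omega.
\end{equation}

The next lemma is our means of imposing terms. Its use of a center goes back to \cite{BV}.

\begin{lem}\label{lem:gate}
Let $O$ be a finite set, $T$ a set of terms supported in $O$, and $G$ a set of terms whose supports meet both $O$ and $O^c$. Let $Y$ be the part of $O$ covered by the supports of $G$. Let $\CM$ be the algebra of operators in $\CA(O)$ commuting with $G$, and $z$ the central support of $P(T)$ in $\CM$.
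\begin{enumerate}
\item If $\omega_\xi=\|\xi\|^2\omega$ on $\CA(Y)$, then $z\xi=\xi$.
\item There are partial isometries $w_0=P(T),w_1,w_2,\dots$ in $P(T)\CM$ such that $\sum_iw_i^*w_i=z$.
\item There is a unitary in $\CM\otimes B(\ell^2)$ which fixes $\xi\otimes|0\rangle$ if $P(T)\xi=\xi$, and maps $\xi\otimes|0\rangle$ into the range of $P(T)$ if $z\xi=\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
An operator in $\CA(O)$ commutes with a term if and only if it commutes with the slices of that term over the sites outside $O$. For the terms in $G$ these slices lie in $\CA(Y)$. So $\CM$ contains $\CA(O\setminus Y)$ and its center lies in $\CA(Y)$. Since $\omega(z)\ge\omega(P(T))=1$, we obtain (1). Part (2) is the comparison theory of projections. Finally, $w=\sum_{i\ge1}w_i\otimes|i\rangle\langle0|$ is a partial isometry with orthogonal initial and final projections, and $w+w^*+1-w^*w-ww^*$ is a unitary as in (3).
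\end{proof}

We deduce that excitations can be moved; compare the isomorphism theorem of \cite{SKK}.

\begin{lem}\label{lem:move}
Let $O$ be a rectangle with sides of length at least $20$. Let $N$ be a $5\times5$ square centered at a boundary site of $O$ at distance at least $10$ from the corners. There are operators $w_i\in\CA(O)$ with the following property. If $\xi$ satisfies the terms within distance $4$ of the boundary of $O$, then $\xi=\sum_iw_i^*w_i\xi$, and each $w_i\xi$ satisfies every term outside $N$ whose support meets $O$ or which is satisfied by $\xi$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:gate}, where $T$ consists of all terms supported in $O$, and $G$ consists of all terms outside $N$ whose supports meet $O$ and $O^c$. Then $Y$ is contained in the collar of width $2$ of $O$, with a gap at $N$. This is a disc, so $z\xi=\xi$ by \eqref{eq:T1}. The vectors $w_i\xi$ satisfy $T$, and the $w_i$ commute with $G$ and with the terms supported outside $O$.
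\end{proof}

\begin{cor}\label{cor:contract}
Let $N$ be a $5\times5$ square with center $o$, and let $m\ge10$. Suppose that $\xi$ satisfies the terms whose distance from $o$ lies in $(m,m+40]$. Then $\xi=\sum_iw_i^*w_i\xi$, where $w_i\in\CA(\{o\}^{+(m+30)})$ and each $w_i\xi$ satisfies every term outside $N$ which lies in $\{o\}^{+(m+40)}$ or is satisfied by $\xi$.
\end{cor}

\begin{proof}
Take $o$ as the origin. Apply Lemma \ref{lem:move} first to $\{o\}^{+(m+10)}$ and the square centered at $(0,m+10)$, then to $[-10,10]\times[0,m+30]$ and $N$.
\end{proof}

A \emph{cone} is a quadrant, a half-plane or the complement of a quadrant, with sides parallel to the axes. Let $R(X)$ be the von Neumann algebra generated by $\CA(X)$ on $H$. It is a factor because $\omega$ is pure. The following proposition is a form of Haag duality; see \cite{KO} for a counterpart under the entanglement bootstrap axioms.

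\begin{prop}\label{prop:haag}
For every cone $\Lambda$, we have $R(\Lambda^c)'\subset R(\Lambda^{+20})$.
\end{prop}

\begin{proof}
Let $x\in R(\Lambda^c)'$. Take a large square $B$ centered at a fixed boundary point of $\Lambda$, and put $P=P(B^c)$ and $X=\Lambda^{+20}\cap B^{+20}$. We claim that $PxP$ commutes with $PyP$ for all $y\in\CA(X^c)$.

Suppose first that $y$ is supported outside $\Lambda^{+2}$. Let $P'$ be the product of the terms in $B^c$ whose supports meet that of $y$. Then $P'yP'$ lies in $\CA(\Lambda^c)$, commutes with $x$ and $P$, and has the same compression by $P$ as $y$. So the claim holds for $y$.

In general we may assume that $y=y_1y_2$, with $y_1$ supported in $X^c\setminus B^{+10}$ and $y_2$ in $X^c\cap B^{+10}$. Put $Q=P((B^{+11})^c)$. The vector $Qy_1\Omega$ lies in $\CA\Omega$ and satisfies all terms outside the disc $D=(B^{+11}\setminus B^{+9})\setminus\Lambda^{+19}$. By \eqref{eq:T2}, it equals $h\Omega$ for some $h\in\CA(D^{+3})$. For $f\in\CA(B^{+3})$ we obtain
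$$Pyf\Omega=Py_2fQy_1\Omega=Py_2fh\Omega=Py_2hf\Omega.$$
The closure of $\CA(B^{+3})\Omega$ contains $PH$, again by \eqref{eq:T2}. Thus $PyP=Py_2hP$. As $y_2h$ is supported outside $\Lambda^{+2}$, the claim follows.

We now reconstruct $PxP$ on $X$, as in \cite{BKK}. Define $x_B$ by $x_By\xi=yPx\xi$ for $y\in\CA(X^c)$ and $\xi\in PH$, and by zero on the orthogonal complement of these vectors. The claim shows that $x_B$ is well defined and that $\|x_B\|\le\|x\|$. It commutes with $\CA(X^c)$, so it lies in $\CA(X)$. Since $x_BP=PxP$, the operators $x_B$ converge strongly to $x$ as $B$ grows.
\end{proof}

\section{Anyons}

\begin{defn}
A \emph{sector} is a representation of $\CA$ whose restriction to $\CA(\Lambda^c)$ is unitarily equivalent to that of the vacuum, for every cone $\Lambda$.
\end{defn}

\begin{prop}\label{prop:sector}
A nonzero representation is a sector if and only if it is generated by vectors each of which satisfies all but finitely many terms.
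\end{prop}

\begin{proof}
On $H$, the product of the terms in a half-plane tends strongly to $1$ as the half-plane recedes. A sector is normal on the algebra of every half-plane, so the same holds in a sector. Using four half-planes, we see that $P(B^c)$ tends to $1$ as the square $B$ grows.

Conversely, let $\xi$ be a vector of a representation $\pi$ which satisfies the terms outside a square $B$, and let $\Lambda$ be a cone. Enlarge $B$ so that it meets $\Lambda$. Let $C$ be the union of $B^{+2}$ and a half-strip in $\Lambda$ running from $B^{+2}$ to infinity. Its complement is an increasing union of discs, so $\omega_\xi=\|\xi\|^2\omega$ on $\CA(C^c)$. The vectors $\pi(x_1x_2)\xi$ with $x_1\in\CA(C)$ and $x_2\in\CA(C^c)$ therefore define normal functionals on $R(C^c)$, and they are total in the subrepresentation generated by $\xi$. Since $C\setminus\Lambda$ is finite, this subrepresentation is normal on $R(\Lambda^c)$. Hence so is $\pi$. Both $\pi$ and the vacuum are faithful representations of this factor, and their commutants are properly infinite because they contain the algebra of a site in $\Lambda$. So they are unitarily equivalent.
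\end{proof}

The tensor product of sectors is constructed in the usual way \cite{DHR,Na,Og}; see \cite{BBC} for Haag duality in the form of Proposition \ref{prop:haag}. We recall what is needed. Call a cone \emph{admissible} if it misses some north-east quadrant, and let $\CA^+$ be the union of the $R(\Lambda)$ for admissible $\Lambda$. Every sector extends to $\CA^+$, normally on each $R(\Lambda)$. A sector $\rho$ acting on $H$ is \emph{localized} in $\Lambda$ if it is the identity on $\CA(\Lambda^c)$. Every sector is equivalent to one localized in a prescribed cone.

Let $\Lambda$ be admissible. By Proposition \ref{prop:haag}, a sector localized in $\Lambda$ maps $R(\Lambda')$ into $R(\Lambda'^{+20})$ for every admissible $\Lambda'\supset\Lambda$, and an intertwiner between two such sectors lies in $R(\Lambda^{+20})$. The sectors localized in admissible cones thus form a strict tensor category, whose unit $\one$ is the vacuum. The tensor product of objects is the composition of endomorphisms of $\CA^+$, and $t\otimes u=t\rho(u)$ for $t:\rho\to\rho'$. Two sectors localized in admissible quadrants at distance more than $50$ commute. The braiding $\varepsilon_{\rho,\sigma}:\rho\sigma\to\sigma\rho$ is the natural family of unitaries which is the identity when, in addition, the quadrant of $\rho$ is north-west and that of $\sigma$ is south-east.

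\begin{defn}
A topological model is \emph{rational} if every sector is a direct sum of irreducible ones, and the irreducible sectors are finite in number and have conjugates. The finite direct sums of irreducible sectors then form a unitary braided fusion category $\CC$, the \emph{category of anyons}.
\end{defn}

The letters $a,b,c$ run through a set of representatives of the irreducible sectors.

Let $Z$ be a finite set containing a $5\times5$ square, and $D$ the smallest rectangle containing $Z$. For a sector $\pi$, let $F_Z(\pi)$ be the space of vectors satisfying all terms outside $Z$. It is a module over the von Neumann algebra $\CD_Z$ of operators in $\CA(D^{+3})$ which commute with these terms.

\begin{lem}\label{lem:local}
Put $P=P(Z^c)$.
\begin{enumerate}
\item For every $x\in\CA$ there is $y\in\CD_Z$ such that $PxP=yP$ in all representations.
\item $F_Z(\pi)\ne0$ for every sector $\pi$.
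\item If the model is rational, then $\CD_Z$ maps onto $\bigoplus_cB(F_Z(c))$.
\end{enumerate}
\end{lem}

\begin{proof}
By (T2) we may replace $x$ by an element of $\CA(D^{+1})$. Multiplying it on both sides by the terms outside $Z$ whose supports meet $D^{+1}$ gives $y$. Part (2) follows from Proposition \ref{prop:sector} and Corollary \ref{cor:contract}. In $\bigoplus_cc$, the image of $\CA$ is weakly dense in the direct sum of the algebras of all bounded operators. By (1), the image of $\CD_Z$ is then weakly dense in $\bigoplus_cB(F_Z(c))$, and it is weakly closed.
\end{proof}

In particular, a state satisfying all terms outside $Z$ is determined by its restriction to $\CD_Z$. In a rational model, every bounded $\CD_Z$-linear map $F_Z(\pi')\to F_Z(\pi)$ is the restriction of a unique intertwiner $\pi'\to\pi$.

\section{The punctured code}

Put $L=400$. For $v\in\Z^2$, the \emph{hole} $N_v$ is the $5\times5$ square centered at $Lv$. The terms outside all holes are called \emph{code terms}. If $S$ is a rectangular array of holes, we write $F_S$ and $\CD_S$ for $F_Z$ and $\CD_Z$, where $Z$ is the union of these holes. Thus $\CD_S$ consists of the operators near the array which commute with the code terms. Both $F_S$ and $\CD_S$ increase with $S$.

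A \emph{cut} of $S$ is a decomposition into two rectangular arrays $S_+$ and $S_-$, with $S_-$ to the left of $S_+$ or below it. We denote by $\Lambda$ the half-plane which contains $S_-$ and is bounded by the line midway between the two arrays. It is admissible.

\begin{lem}\label{lem:split}
For every $\zeta\in F_S(\pi)$ there are a sector $\rho$ and a vector $\eta\in F_{S_-}(\rho)$ such that $\omega_\zeta=\omega_\eta$ on $\CA(\Lambda)$. The same holds for $S_+$ and $\Lambda^c$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:move} to rectangles $O_n\subset\Lambda^c$ which contain the holes of $S_+$ at distance at least $10$ from their boundaries, and to squares $N_n$ tending to infinity. The functionals $\chi_n=\sum_i\omega_{w_i\zeta}$ agree with $\omega_\zeta$ on $\CA(\Lambda)$, and they satisfy all terms outside $N_n$ and the holes of $S_-$. Apply (T2) to the smallest rectangle containing the latter holes. It shows that the restriction of $\chi_n$ to any finite region is eventually constant. The GNS representation of the limit is a sector by Proposition \ref{prop:sector}. The other case is symmetric.
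\end{proof}

\begin{const}\label{const:product}
Let $\CK_\Lambda\subset H$ be the space of vectors satisfying the terms outside $\Lambda^{+1}$. For $\eta\in\CK_\Lambda$, the map $x\Omega\mapsto x\eta$, where $x$ is supported outside $\Lambda^{+2}$, is bounded by \eqref{eq:T1}. Extend it by zero on the orthogonal complement. Proposition \ref{prop:haag} then gives
$$\eta=h\Omega,\qquad h\in R(\Lambda^{+22}).$$
Let $\xi$ be a vector of a sector $\pi$ which satisfies the terms in $\Lambda^{+101}$. Then $\omega_\xi=\|\xi\|^2\omega$ on $R(\Lambda^{+100})$. Hence for $h\in R(\Lambda^{+100})$ the vector
$$\xi\cdot h\Omega=\pi(h)\xi$$
depends only on $\xi$ and $h\Omega$, and its norm is $\|\xi\|\,\|h\Omega\|$.

If $\rho$ is localized in $\Lambda$, then $F_{S_-}(\rho)\subset\CK_\Lambda$. So $\xi\cdot\eta$ is defined for $\xi\in F_{S_+}(\pi)$ and $\eta\in F_{S_-}(\rho)$, and we regard it as a vector of the sector $\pi\rho$.
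\end{const}

For intertwiners $t:\pi\to\pi'$ and $u:\rho\to\rho'$, with $\rho$ and $\rho'$ localized in $\Lambda$, we have $u\in R(\Lambda^{+20})$ and therefore
\begin{equation}\label{eq:natural}
(t\otimes u)(\xi\cdot\eta)=t\xi\cdot u\eta.
\end{equation}
We use this formula to extend the product to sectors $\rho$ localized in any admissible cone.

\begin{lem}\label{lem:product}
The product has the following properties.
\begin{enumerate}
\item $\xi\cdot\eta\in F_S(\pi\rho)$, and the algebras $\CD_{S_+}$ and $\CD_{S_-}$ act on it through $\xi$ and $\eta$ respectively.
\item $\xi\cdot\Omega=\xi$ and $\Omega\cdot\eta=\eta$. For two parallel cuts, $(\xi\cdot\eta_1)\cdot\eta_2=\xi\cdot(\eta_1\cdot\eta_2)$.
\item Let two perpendicular cuts divide $S$ into four arrays. Let $\xi,\eta_{nw},\eta_{se},\eta_{sw}$ belong to the north-east, north-west, south-east and south-west arrays, in sectors $\pi,\rho_{nw},\rho_{se},\rho_{sw}$. Then
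$$(\xi\cdot\eta_{se})\cdot(\eta_{nw}\cdot\eta_{sw})
=(1\otimes\varepsilon_{\rho_{nw},\rho_{se}}\otimes1)\big((\xi\cdot\eta_{nw})\cdot(\eta_{se}\cdot\eta_{sw})\big).$$
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:natural} we may localize the sectors as we please.

(1) Let $\rho$ be localized in $\Lambda$, and write $\eta=h\Omega$ with $h\in R(\Lambda^{+22})$. If $x$ is supported outside $\Lambda^{+22}$, then $\pi\rho(x)\pi(h)\xi=\pi(h)\pi(x)\xi$. If $x$ is supported in $\Lambda^{+50}$, then $\rho(x)\in R(\Lambda^{+70})$, so that
\begin{equation}\label{eq:left}
\pi\rho(x)(\xi\cdot\eta)=\xi\cdot\rho(x)\eta.
\end{equation}
Every term, and every element of $\CD_{S_\pm}$, is of one of these two kinds.

(2) The first two identities are immediate. For the third, localize the sector $\rho_i$ of $\eta_i$ in the half-plane of the corresponding cut and write $\eta_i=h_i\Omega$. Both sides equal $\pi(\rho_1(h_2)h_1)\xi$.

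(3) Localize each of $\rho_{nw},\rho_{se},\rho_{sw}$ in the smallest quadrant of the corresponding type which contains its holes. The argument of Construction \ref{const:product} gives $\eta_{nw}=h_{nw}\Omega$, with $h_{nw}$ in the algebra of the $22$-neighborhood of the north-west quadrant, and similarly for the other two vectors. The three operators commute, and each is fixed by the other two endomorphisms. Both products therefore equal $\pi(h_{sw}h_{nw}h_{se})\xi$, and the braiding is the identity.
\end{proof}

\begin{prop}\label{prop:factor}
Suppose that the model is rational. Equip $\Hom(ab,c)$ with the inner product $\tr(t^*t')$, where $\tr$ is the categorical trace on $\End(ab)$ normalized by $\tr(1)=1$. For every cut of $S$, the map
$$\bigoplus_{a,b}\Hom(ab,c)\otimes F_{S_+}(a)\otimes F_{S_-}(b)\longrightarrow F_S(c),\qquad
t\otimes\xi\otimes\eta\mapsto t(\xi\cdot\eta),$$
is unitary.
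\end{prop}

\begin{proof}
We first show that the map is an isometry. Distinct summands have orthogonal images by Lemmas \ref{lem:local}(3) and \ref{lem:product}(1). Localize all sectors in $\Lambda$, fix a unit vector $\xi\in F_{S_+}(a)$, and let $J$ be the isometry $\eta\mapsto\xi\cdot\eta$ on $\CK_\Lambda$.

Let $\rho,\rho'\in\CC$ and $u\in\Hom(a\rho',a\rho)$. By \eqref{eq:left}, the operator $J^*uJ$ on $\CK_\Lambda$ intertwines $\rho'(x)$ and $\rho(x)$ whenever $x$ is a term in $\Lambda^{+1}$, or $x\in\CD_D$ for a large rectangle $D\subset\Lambda^{+1}$. It therefore restricts to a $\CD_D$-linear map $F_D(\rho')\to F_D(\rho)$, which comes from a unique $E(u)\in\Hom(\rho',\rho)$. By uniqueness, $E(u)$ is independent of $D$. The union of the $F_D(\rho')$ is dense in $\CK_\Lambda$, so
$$J^*uJ=E(u)|_{\CK_\Lambda}.$$
Clearly $E(1)=1$, and $E((1_a\otimes t)u)=tE(u)$ by \eqref{eq:natural}. Moreover $E(u\otimes1_\sigma)=E(u)\otimes1_\sigma$, because tensoring on the right does not change an operator.

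These properties determine $E$. Indeed, let $r:\one\to\bar aa$ and $\bar r:\one\to a\bar a$ be standard solutions of the conjugate equations. Then $u=(1_a\otimes t)(\bar r\otimes1_a\otimes1_{\rho'})$, where $t=(r^*\otimes1_\rho)(1_{\bar a}\otimes u)$. Hence $E(u)=t\,(E(\bar r\otimes1_a)\otimes1_{\rho'})$, and $E(\bar r\otimes1_a)\in\Hom(\one,\bar aa)$ is a multiple of $r$. So $E$ is the normalized partial trace over $a$. Taking $\rho=\rho'=b$ and polarizing in $\xi$, we obtain
$$\langle\xi\cdot\eta,\,u(\xi'\cdot\eta')\rangle=\tr(u)\langle\xi,\xi'\rangle\langle\eta,\eta'\rangle\qquad(u\in\End(ab)).$$
This proves that the map is an isometry.

By Lemma \ref{lem:split}, the commuting algebras $\CD_{S_+}$ and $\CD_{S_-}$ act on $F_S(c)$ through the quotients in Lemma \ref{lem:local}(3). Thus
$$F_S(c)=\bigoplus_{a,b}M_{ab}\otimes F_{S_+}(a)\otimes F_{S_-}(b)$$
for some Hilbert spaces $M_{ab}$. It remains to show that $\dim M_{ab}\le\dim\Hom(ab,c)$.

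Let $S_0$ be the next column or row of holes on the far side of $S_-$. Choose unit vectors $\eta\in F_{S_-}(b)$ and $\bar\eta\in F_{S_0}(\bar b)$. By the first part, $\eta\cdot\bar\eta$ has a nonzero component in the vacuum summand of $b\bar b$. Lemma \ref{lem:local}(3) provides $y\in\CD_{S_-\cup S_0}$ which maps this component to $\Omega$. We multiply $y$ on the left by the terms in the holes of $S_-\cup S_0$, which does not affect this property. Then $\zeta\mapsto y(\zeta\cdot\bar\eta)$ is a $\CD_{S_+}$-linear map $F_S(c)\to F_{S_+}(c\bar b)$.

Localize $\bar b$ in the half-plane of the cut between $S$ and $S_0$, and write $\bar\eta=h\Omega$. Then
$$\|y(\zeta\cdot\bar\eta)\|^2=\omega_\zeta(k),\qquad k=h^*\bar b(y^*y)h\in R(\Lambda).$$
Let $\zeta\in M_{ab}\otimes F_{S_+}(a)\otimes\eta$. Then $\omega_\zeta=\|\zeta\|^2\omega_\eta$ on $\CD_{S_-}$, hence on $R(\Lambda)$ by Lemmas \ref{lem:split} and \ref{lem:local}(1). Also $\omega_\eta(k)=\|y(\eta\cdot\bar\eta)\|^2>0$. So $M_{ab}\otimes F_{S_+}(a)$ embeds in $F_{S_+}(c\bar b)$ as a module, and
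$$\dim M_{ab}\le\dim\Hom(a,c\bar b)=\dim\Hom(ab,c).\qedhere$$
\end{proof}

Let $\CK\subset H$ be the space of vectors satisfying all code terms. It is the closure of the union of the $F_S(\one)$. When two models are considered, we distinguish their data by the indices $1$ and $2$.

\begin{thm}\label{thm:logical}
Suppose that two rational models have braided equivalent categories of anyons. There is a unitary $U:\CK_1\to\CK_2$ with $U\Omega_1=\Omega_2$ which, for every rectangular array $S$, carries the restriction of $\CD_{1,S}$ to $\CK_1$ onto the restriction of $\CD_{2,S}$ to $\CK_2$.
\end{thm}

\begin{proof}
A monoidal equivalence of unitary fusion categories is monoidally isomorphic to a unitary one \cite{Re}. We use a unitary braided equivalence to identify the two categories, and suppress its structure maps. We construct unitary natural isomorphisms $U_S:F_{1,S}\to F_{2,S}$ such that $U_S\Omega_1=\Omega_2$ and, for every cut,
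\begin{equation}\label{eq:U}
U_S(\xi\cdot\eta)=U_{S_+}\xi\cdot U_{S_-}\eta.
\end{equation}

If $S$ is a single hole, the spaces $F_{i,S}(a)$ are nonzero and carry an action of the algebra of its central site, so they are infinite-dimensional. Choose any unitaries between them which match $\Omega_1$ with $\Omega_2$.

For larger $S$, Proposition \ref{prop:factor} shows that \eqref{eq:U} defines a unitary natural isomorphism for each cut. We check by induction that two cuts give the same result. If they are parallel, the images of triple products under intertwiners are total in $F_{1,S}(c)$, and the two definitions agree on them by Lemma \ref{lem:product}(2). If they are perpendicular, use fourfold products and Lemma \ref{lem:product}(3). Here we use that the equivalence preserves the braiding.

If $S\subset S'$, then $S$ is obtained from $S'$ by at most four cuts. By Lemma \ref{lem:product}(2), $U_{S'}$ extends $U_S$. So the unitaries $U_S$ on the vacuum sector define $U$. Given $x_1\in\CD_{1,S}$, Lemma \ref{lem:local}(3) provides $x_2\in\CD_{2,S}$ with $U_Sx_1=x_2U_S$ in every irreducible sector. By \eqref{eq:U}, Lemma \ref{lem:product}(1) and Proposition \ref{prop:factor}, we have $U_{S'}x_1=x_2U_{S'}$ for all $S'\supset S$. Hence $Ux_1=x_2U$. The reverse inclusion follows by symmetry.
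\end{proof}

\begin{rem}
By Proposition \ref{prop:factor}, the operators of the code on $n$ holes are morphisms of $\CC$ between $n$-fold tensor products, tensored with operators on multiplicity spaces. The braiding enters only through the interchange law of Lemma \ref{lem:product}(3), just as it enters the tensor product of the self-enriched category $\CC^\sharp$ of \cite{KZ1}. In this sense every lattice realization of $\CC$ contains the canonical one.
\end{rem}

\section{Classification}

Let $\CS$ be the algebra of an auxiliary lattice. A \emph{code state} is a state on $\CA\otimes\CS$ which satisfies all code terms. A circuit on $\CA\otimes\CS$ is \emph{logical} if its gates commute with the code terms.

\begin{prop}\label{prop:decoder}
For every topological model there are a lattice $\CE$ and a circuit $\delta$ on $\CA\otimes\CE$ with the following property. For a state $\chi$ on $\CA\otimes\CS$, let $\chi^\delta$ be the result of applying $\delta$ to $\chi\otimes0$. Then $\chi^\delta$ is a code state. If $\chi$ is a code state, then every gate acts trivially and $\chi^\delta=\chi\otimes0$.
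\end{prop}

\begin{proof}
The circuit has three layers. Each gate is given by Lemma \ref{lem:gate}(3) and uses a fresh ancilla from $\CE$. In each case $T$ consists of code terms, which proves the last assertion. By the \emph{grid} we mean the horizontal and vertical lines through the centers of the holes.

In the first layer there is a gate for each cell of the grid. Here $O$ is the set of sites of the cell at distance at least $10$ from the grid, $T$ consists of all terms supported in $O$, and $G$ is empty. Thus $z=1$. After this layer, all terms at distance at least $11$ from the grid are satisfied.

In the second layer there is a gate for each edge of the grid. For the edge from $(0,0)$ to $(L,0)$ take $O=[40,L-40]\times[-30,30]$, and translate or rotate this rectangle for the other edges. Let $T$ consist of all terms supported in $O$. Let $G$ consist of the terms at distance at least $20$ from the grid whose supports meet $O$ and $O^c$. Then $Y$ lies in the union of two U-shaped discs, one on each side of the edge, at distance at least $19$ from the grid. By \eqref{eq:T1} the state agrees with $\omega$ on $Y$, so $z=1$ in this state. The rectangles are disjoint, and no term meets two of them. After this layer, the terms at distance at least $20$ from the grid are satisfied, and so are the terms supported in the rectangles. These include all terms at distance more than $40$ from the centers of the holes.

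In the third layer there is a gate for each hole $N_v$. Take $O=\{Lv\}^{+80}$. Let $T$ consist of the terms outside $N_v$ supported in $O$, and $G$ of all terms whose supports meet $O$ and $O^c$. Let $\xi$ be a vector representing the current state. By Corollary \ref{cor:contract} with $m=40$, we have $\xi=\sum_iw_i^*w_i\xi$, where $w_i\in\CM$ and $w_i\xi$ satisfies $T$. Since $z$ is central in $\CM$, it follows that $z\xi=\xi$. After this layer all code terms are satisfied.
\end{proof}

\begin{lem}\label{lem:transport}
In the situation of Theorem \ref{thm:logical}, there is for every $\CS$ a bijection $\Phi$ from the code states on $\CA_1\otimes\CS$ to those on $\CA_2\otimes\CS$. It satisfies $\Phi\omega_1=\omega_2$, and $\Phi(\chi\otimes\chi')=\Phi\chi\otimes\chi'$ for any state $\chi'$ on a further lattice. Two code states differ by a logical circuit if and only if their images do.
\end{lem}

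\begin{proof}
On any finite region $X$, a code state $\chi$ agrees with a normal state on the tensor product of $\CK_1$ with the Hilbert space of $\CS(X)$. To see this, restrict $\chi$ to a large neighborhood of $X$ and take the product with $\omega_1$ on the remaining sites of $\CA_1$. The result is normal in the vacuum representation and satisfies all but finitely many terms. So all but finitely many gates of $\delta$ act trivially on it. After applying $\delta$ it is therefore a normal code state, and it agrees on $X$ with $\chi^\delta=\chi\otimes0$.

Let $y$ be a local operator of $\CA_2\otimes\CS$. Multiply it on both sides by the code terms whose supports meet its own. This shows that its compression to $\CK_2$ is the restriction of an element of $\CD_{2,S}\otimes\CS(X)$ for some $S$ and $X$. Under $U$, that restriction corresponds to the restriction of some $y'\in\CD_{1,S}\otimes\CS(X)$. Put $(\Phi\chi)(y)=\chi(y')$. For normal states this is conjugation by $U$. By the first paragraph, $\Phi\chi$ is therefore a well-defined code state for every $\chi$, and $U^*$ defines the inverse map. The two formulas are clear.

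A gate of a logical circuit lies in $\CD_{1,S}\otimes\CS(X)$, with $S$ and $X$ of bounded size. Unitaries lift along normal surjections of von Neumann algebras. So the gate corresponds under $U$ to a unitary in $\CD_{2,S}\otimes\CS(X)$. After splitting each layer into finitely many layers, these unitaries form a logical circuit. The map $\Phi$ intertwines the two circuits, because each expectation value involves only finitely many gates.
\end{proof}

The following lemma adapts the swap argument of \cite{ANW}.

\begin{lem}\label{lem:swap}
Let $\chi$ be a state on $\CA\otimes\CS$, and $\chi'$ a state on a second copy $\CA'$ of $\CA$. Then $\chi^\delta\otimes\chi'$ and $(\chi')^\delta\otimes\chi$ differ by a logical circuit. In the latter state, $\chi$ is placed on $\CA'\otimes\CS$ and $\chi'$ on $\CA$.
\end{lem}

\begin{proof}
Let $\sigma_s$ be the unitary which swaps the site $s$ of $\CA$ with that of $\CA'$, and let $\tilde\sigma_s$ be its conjugate by the gates of $\delta$. This is a self-adjoint unitary supported near $s$. Let $Q_s$ be the product of the code terms whose supports meet that of $\tilde\sigma_s$. The self-adjoint contraction $c_s=Q_s\tilde\sigma_sQ_s$ commutes with all code terms. So does the unitary $g_s=\operatorname{sgn}(c_s)$, where $\operatorname{sgn}(0)=1$.

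Let $\zeta$ be a vector representing $\psi^\delta$, for any state $\psi$ on $\CA\otimes\CS\otimes\CA'$. Then $\tilde\sigma_s\zeta$ represents the state obtained by first swapping the site $s$ in $\psi$ and then applying $\delta$. By Proposition \ref{prop:decoder}, both vectors satisfy the code terms. Hence $c_s\zeta=\tilde\sigma_s\zeta$ and $c_s^2\zeta=\zeta$, so that $g_s\zeta=\tilde\sigma_s\zeta$. By induction, any finite product of the $g_s$ acts on $\zeta$ as the corresponding product of the $\tilde\sigma_s$. Arrange all the $g_s$ into finitely many layers, and take $\psi=\chi\otimes\chi'$.
\end{proof}

We also need a form of Kitaev's swindle. We include the proof, and refer to \cite{JST} for the general relation between invertible states and QCAs.

\begin{lem}\label{lem:swindle}
If $\iota$ is invertible, then $\iota\otimes0=0\circ\alpha$ for a QCA $\alpha$.
\end{lem}

\begin{proof}
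Enlarging the lattice of $\iota'$, we have $\iota\otimes\iota'=0\circ\gamma$ for a circuit $\gamma$. Stack lattices numbered $1,2,3,\dots$, the odd ones being copies of the lattice of $\iota$ and the even ones of that of $\iota'$. Let $\gamma_1$ apply $\gamma$ to the pairs $(1,2),(3,4),\dots$, and let $\gamma_2$ apply it to the pairs $(3,2),(5,4),\dots$. These are automorphisms of the algebra of operators supported on finitely many sites of the stack. The automorphism $\alpha=\gamma_1\gamma_2^{-1}$ satisfies $0\circ\alpha=\iota\otimes0$. Both $\alpha$ and $\alpha^{-1}$ enlarge horizontal supports by a bounded amount.

Regard each column as a single site, whose Hilbert space is the infinite tensor product defined by $0$. The GNS representations of $0$ and of $\iota\otimes0$ are both normal on the columns over any finite region, and $\alpha$ carries one to the other. So $\alpha$ and $\alpha^{-1}$ are normal on these algebras, and $\alpha$ extends to a QCA.
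\end{proof}

\begin{thm}\label{thm:main}
Let $\omega_1$ and $\omega_2$ be the ground states of two rational topological models, with categories of anyons $\CC_1$ and $\CC_2$. The following conditions are equivalent:
\begin{enumerate}
\item $\CC_1\simeq\CC_2$ as braided fusion categories;
\item $\omega_2\sim\omega_1\otimes\iota$ for an invertible state $\iota$;
\item $\omega_2\otimes0=(\omega_1\otimes0)\circ\alpha$ for a QCA $\alpha$.
\end{enumerate}
\end{thm}

\begin{proof}
$(1)\Rightarrow(2)$. Let $\delta_1,\delta_2$ be the circuits of Proposition \ref{prop:decoder} for the two models, and let $\Phi$ be as in Lemma \ref{lem:transport}. Put
$$\iota=\Phi(0^{\delta_1}),\qquad\iota'=\Phi^{-1}(0^{\delta_2}).$$
Apply Lemma \ref{lem:swap} in the first model, with $\chi=\omega_1$ and $\chi'=0$. Since $\omega_1$ is a code state, $\omega_1\otimes0\otimes0$ and $0^{\delta_1}\otimes\omega_1$ differ by a logical circuit. In the latter state, $\omega_1$ lives on an auxiliary lattice. Applying $\Phi$ gives
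$$\omega_2\sim\iota\otimes\omega_1.$$
Now apply Lemma \ref{lem:swap} in the second model, with $\chi=\iota$ and $\chi'=0$. Since $\iota$ is a code state, $\iota\otimes0\otimes0$ and $0^{\delta_2}\otimes\iota$ differ by a logical circuit. Applying $\Phi^{-1}$ gives $0^{\delta_1}\sim\iota'\otimes\iota$. But $0^{\delta_1}\sim0$ by definition, so $\iota$ is invertible.

$(2)\Rightarrow(3)$. This follows from Lemma \ref{lem:swindle}, since a circuit is a QCA.

$(3)\Rightarrow(1)$. Stacking a model with the product model for $0$ gives a topological model. By Proposition \ref{prop:sector}, the second lattice acts in each of its sectors by a multiple of the irreducible GNS representation of $0$. So stacking does not change the category of anyons. The automorphism $\alpha$ identifies the two vacuum representations. Both $\alpha$ and $\alpha^{-1}$ map the algebra of a cone into that of a bounded neighborhood of it. Conjugation by $\alpha$ therefore preserves sectors, admissible localization, composition and the condition defining the braiding; see also \cite{BBC}.
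\end{proof}

Taking a product state for $\omega_1$, we obtain:

\begin{cor}\label{cor:inv}
If every sector of a topological model is a multiple of the vacuum, then its ground state is invertible. After adding ancillas, it is the image of a product state under a QCA.
\end{cor}

\section{Chiral models}

In this section we show that Theorem \ref{thm:main} is not confined to Drinfeld centers. Lattice states built from chiral conformal field theories were proposed by Sopenko \cite{So}. We use conformal nets, for which the terms commute exactly.

Let $\CN$ be a conformal net of finite index \cite{KLM,BDH}. Its representations are direct sums of finitely many irreducible ones $H_\lambda$, among them the vacuum $H_0$, and the finite sums form a rigid category under Connes fusion $\boxtimes$. We use the following results of \cite{BDH}. A compact oriented surface $\Sigma$ without closed components has a Hilbert space $V(\Sigma)$, on which the nets of its boundary circles act and commute. A disc gives $H_0$, and an annulus gives $\bigoplus_\lambda H_\lambda\otimes H_{\bar\lambda}$. Disjoint union corresponds to the tensor product, and gluing along intervals to Connes fusion over the algebra of those intervals. Hence, for a disc with $n$ holes,
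\begin{equation}\label{eq:blocks}
V(\Sigma)\simeq\bigoplus_{\lambda_1,\dots,\lambda_n}(H_{\lambda_1}\boxtimes\dots\boxtimes H_{\lambda_n})\otimes H_{\bar\lambda_1}\otimes\dots\otimes H_{\bar\lambda_n},
\end{equation}
where the outer boundary acts on the first factor. In particular, the subspace on which one hole is in the vacuum vector is the Hilbert space of the surface with that hole filled in.

\begin{const}\label{const:chiral}
Place a disc with Hilbert space $H_0$ at each site, and join neighboring discs by bands attached along disjoint intervals. For a finite set $X$, let $\Sigma_X$ be the surface formed by the discs in $X$ and the bands between them.

The two intervals along which a band is attached generate a type III factor $A$. By the split property, the vacuum space of the band is a normal $A$-module. Fix an isomorphism of this module with the standard module $L^2A$. Fusion with the band then changes neither the underlying Hilbert space nor any operator commuting with $A$. In this way $V(\Sigma_X)$ is identified with $H_X=\bigotimes_{s\in X}H_0$, and the algebra of a boundary interval acts by operators supported on the sites next to it.

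Each plaquette is a boundary circle of the surface formed by its four corners. Its term is the projection onto the subspace where this circle is in the vacuum vector. These terms commute. We group the sites into $10\times10$ blocks, and assign each plaquette to the block of its lower left corner.
\end{const}

\begin{prop}\label{prop:chiral}
The model of Construction \ref{const:chiral} is topological and rational. Its irreducible sectors and their fusion rules are those of $\CN$.
\end{prop}

\begin{proof}
Let $D$ be a disc of blocks, and $X_0$ its neighborhood of width $2$ in the original lattice. If all plaquette terms of $\Sigma_{X_0}$ are imposed, the remaining space is $H_0$ by \eqref{eq:blocks}. It is irreducible under the net of the outer boundary, which commutes with $\CA(D)$. This proves (T1).

Now impose only the terms outside $D$. The remaining subspace of $H_{X_0}$ has the form $\bigoplus_\lambda H_\lambda\otimes M_\lambda$, with all $M_\lambda$ nonzero. Let $X\supset X_0$ be a large square. Adding the further discs and bands and imposing their terms is a functor on representations of the outer net. It amounts to attaching a collar, so it sends $H_\lambda$ to $H_\lambda$. The remaining subspace of $H_X$ is thus $\bigoplus_\lambda H_\lambda\otimes M_\lambda$, with the same spaces $M_\lambda$. An operator supported away from the boundary of $X$ commutes with the outer net, so its compression lies in $\bigoplus_\lambda B(M_\lambda)$. Every element of this algebra is implemented by an operator on $X_0$. This proves (T2).

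It also shows that the states satisfying all terms outside $D$ correspond to the normal states of $\bigoplus_\lambda B(M_\lambda)$. By Proposition \ref{prop:sector}, every sector is therefore a direct sum of irreducible ones, and these are labelled by the $\lambda$.

To find conjugates, take four consecutive holes in a row, numbered from left to right. By gluing along intervals, the code space of a neighborhood of them is
$$\bigoplus(H_{\lambda_1}\boxtimes\dots\boxtimes H_{\lambda_4})\otimes M_{\lambda_1}\otimes\dots\otimes M_{\lambda_4}.$$
Operators on consecutive holes act through intertwiners of the corresponding factors. Let $e\in\CD_{\{2,3\}}$ be the projection onto the vacuum summand of $H_{\lambda_2}\boxtimes H_{\lambda_3}$. Choose unit vectors $\zeta_-\in F_{\{1,2\}}(\one)$ and $\zeta_+\in F_{\{3,4\}}(\one)$, each given by the coevaluation $H_0\to H_\lambda\boxtimes H_{\bar\lambda}$ and a vector in each of the two multiplicity spaces. The vector $\zeta_+\cdot\zeta_-$ is given by the product of the two coevaluations. By rigidity, the expectation of $e$ in it is $d_\lambda^{-2}>0$, where $d_\lambda$ is the dimension of $\lambda$.

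By Lemma \ref{lem:split}, $\zeta_+$ agrees with some $\xi\in F_{\{3\}}(a)$ to the left of the line midway between the holes $3$ and $4$. Likewise $\zeta_-$ agrees with some $\eta\in F_{\{2\}}(b)$ to the right of the line midway between the holes $1$ and $2$. Here $a$ and $b$ are the irreducible sectors labelled by $\lambda$ and $\bar\lambda$.

Replacing $\zeta_+$ by $\xi$, and then $\zeta_-$ by $\eta$, does not change the expectation of $e$. Indeed, localize the sectors $\rho_-$ and $\rho_+$ of the two factors in the smallest south-west and south-east quadrants containing the holes $1,2$ and $3,4$ respectively. These sectors commute. Write the factors as $h_-\Omega$ and $h_+\Omega$, as in Lemma \ref{lem:product}(3). The expectation is the value of the state of the right factor on $h_-^*\rho_-(e)h_-$. It is also the value of the state of the left factor on $h_+^*\rho_+(e)h_+$. These operators lie in the algebras of the two half-planes just mentioned.

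It follows that $ab$ contains the vacuum, and so does $ba$. For an admissible cone $\Lambda$, the sectors localized in $\Lambda$ form a full subcategory of the endomorphisms of the infinite factor $R(\Lambda^c)'$. If two irreducible endomorphisms of an infinite factor have both composites containing the identity, then they have finite index and are conjugate \cite{Lo}. So the model is rational. Finally, comparing Proposition \ref{prop:factor} for two holes with \eqref{eq:blocks} identifies the fusion rules.
\end{proof}

\begin{exam}
The loop group net of $SU(2)$ at level $1$ gives a model with two anyon types, both invertible. Its category of anyons has dimension $2$, which is not the square of the dimension of a fusion category. So it is not the Drinfeld center of a fusion category. Nevertheless, by Theorem \ref{thm:main}, every rational topological model with the same category has the same ground state, up to a circuit and an invertible state.
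\end{exam}

\end{document}
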